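\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{definition}[theorem]{Definition}

\def\eps{\varepsilon}
\def\E{\mathbb{E}}
\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\renewcommand{\P}{\mathbb{P}}
\def\la{\langle}
\def\ra{\rangle}
\newcommand{\Res}{\mathrm{Res}}
\begin{document}

\title{Roots away from the unit circle: irreducibility of random polynomials and a problem of Tur\'an}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f_n(z)=\sum_{k=0}^n\eps_kz^k$ have i.i.d.\ non-constant integer coefficients. We show that, given $\eps_0\eps_n\neq0$, the polynomial $f_n$ is irreducible with probability tending to one. We assume nothing about the tails of the coefficients and use no unproved hypothesis. The same method shows that every monic integer polynomial can be made irreducible, without changing its degree, by altering its coefficients by a total amount bounded by an absolute constant. This solves a problem of Tur\'an from 1962 for all monic polynomials, and more generally whenever the leading or the constant coefficient is at most $\exp(n^{1/20})$ in absolute value. Both results come from the roots that stay away from the unit circle.
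\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the factorization over $\Q$ of the random polynomial
\[
f_n(z)=\sum_{k=0}^n\eps_kz^k
\]
with independent integer coefficients, and what the location of its roots says about that factorization.

The roots of $f_n$ have a long history. Kac \cite{kac} found the expected number of real roots for Gaussian coefficients, and \v{S}paro and \v{S}ur \cite{sparo} showed that under a mild moment condition almost all roots approach the unit circle. Shepp and Vanderbei \cite{SV} asked how close the nearest ones come. The answer is of order $n^{-1}$ for real roots, by work of Michelen \cite{michelen}, and of order $n^{-2}$ for complex roots, by work of Michelen and Sahasrabudhe \cite{MS} in the Gaussian case. We will look at the opposite extreme, the roots farthest outside the circle.

On the arithmetic side, Odlyzko and Poonen \cite{OP} conjectured that a random polynomial with coefficients in $\{0,1\}$ and $\eps_0=\eps_n=1$ is irreducible with high probability. Konyagin \cite{konyagin} excluded factors of degree at most $cn/\log n$. Bary-Soroker and Kozma \cite{BSK}, and then Bary-Soroker, Koukoulopoulos and Kozma \cite{BSKK}, proved irreducibility for several families of distributions, including the uniform distribution on at least $35$ consecutive integers. Kogler \cite{kogler} recently proved the Odlyzko--Poonen conjecture itself; see \cite{BBK} for recent work on Galois groups. Breuillard and Varj\'u \cite{BV} treated general distributions, assuming the Riemann hypothesis for Dedekind zeta functions and a bound $\exp(n^{1/10})$ on the coefficients. They asked whether some bound on the coefficients is necessary. For irreducibility with probability tending to one under a fixed law, neither assumption is needed.

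\begin{theorem}\label{th:random}
Let $\{\eps_k\}$ be i.i.d.\ integer-valued random variables that are not almost surely constant. Then
\[
\P(f_n\text{ is irreducible over }\Q\mid \eps_0\eps_n\neq0)\to1\qquad\text{as }n\to\infty .
\]
\end{theorem}

Our proof changes only a bounded number of coefficients at the decisive step, and so it also applies to the worst-case version of the question. Write $\|f\|$ for the sum of the absolute values of the coefficients of $f$. In 1962 Tur\'an posed the following problem (see \cite{schinzel1,filaseta}).

\begin{problem}
Is there an absolute constant $C$ such that for every $f\in\Z[x]$ of degree $n$ there is a $g\in\Z[x]$, irreducible over $\Q$ and of degree at most $n$, with $\|f-g\|\leq C$?
\end{problem}

Eisenstein's criterion at the prime $2$ gives $\|f-g\|\le n+2$. Schinzel \cite{schinzel2} obtained distance $3$ when the degree of $g$ may be much larger than $n$, and Banerjee and Filaseta \cite{BF} reduced the degree required. Small degrees have been checked by computer \cite{BH,FM}. Gy\H{o}ry \cite{gyory} showed that it suffices to change the constant term, by an amount depending on $n$ and on the number of primes dividing the leading coefficient. We are not aware of an earlier bound of the form $o(n)$ in Tur\'an's problem, even for monic polynomials.

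\begin{theorem}\label{th:turan}
There is an absolute constant $C$ with the following property. Let $f=\sum_{k=0}^na_kx^k\in\Z[x]$ have degree $n\geq1$ and satisfy $\min(|a_0|,|a_n|)\leq\exp(n^{1/20})$. Then there is a $g\in\Z[x]$ of degree $n$, irreducible over $\Q$, with $\|f-g\|\leq C$. If $f$ is monic then $g$ may be taken monic.
\end{theorem}

There is no restriction on the other coefficients. The constant is effective but very large. We do not settle Tur\'an's problem when both $|a_0|$ and $|a_n|$ exceed $\exp(n^{1/20})$.

To see why a distant root should matter, let $P$ be monic with one large, well-separated root, and let $b$ be a small integer. The roots of $P+b$ lie in the set $\{|P|\le |b|\}$, whose logarithmic capacity is barely above $1$. If $P+b$ is reducible, then one of its factors has no root in the component of this set containing the large root. Deleting that component pushes the capacity below $1$, and a set of capacity below $1$ contains few complete sets of conjugate algebraic integers.

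\subsection{Overview and Organization}

In Section \ref{sec:far} we find roots far enough from the unit circle. A random polynomial has them with high probability, and an arbitrary polynomial acquires one after a bounded change in one coefficient (the root may be $p$-adic). In Section \ref{sec:isolate} we show that after a few more changes, all roots outside a disc slightly larger than the unit disc are strongly separated from each other.

Section \ref{sec:few} contains the main estimate. Such a polynomial has at most $n^{17}$ pairwise coprime reducible neighbors of a certain kind, however large its middle coefficients are. To each reducible neighbor we attach a vector in a Hilbert space. Integrality of resultants makes these vectors nearly orthogonal, while the separated roots give each of them a large projection on a fixed subspace of small dimension. In Section \ref{sec:proofs} we choose a sparse neighbor at random from a much larger supply and deduce both theorems.

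Several ingredients have precedents. The capacity argument above is Fekete's \cite{fekete}, and its Hilbert space form resembles Mumford's gap principle \cite{mumford}. The conclusion is an arithmetic analogue of Stein's bound \cite{stein} on the number of reducible fibers of a polynomial in two variables. Smearing points over small circles is a standard device, used for instance by Favre and Rivera-Letelier \cite{FRL}. Our use of critical values is in the spirit of the argument of Michelen and Yakir \cite{MY} against double zeros. The use of an arithmetic progression of exponents in Lemma \ref{lem:sparse} is due to Konyagin \cite{konyagin}.

\subsection{Notation}

Roots are counted with multiplicity, and reducibility is over $\Q$. For $P=a\prod(x-\alpha)$ let $m(P)=\log|a|+\sum\log^+|\alpha|$ be the logarithmic Mahler measure. It is additive over products, and $0\le m(P)\leq\log\|P\|$ for non-zero $P\in\Z[x]$. We write $\mathbb{D}(z,r)$ for an open disc.

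The parameters $B,T,\eta$ below are fixed. Implicit constants, $o(1)$ terms and the meaning of ``$n$ large'' may depend on them, but never on the polynomials involved. From Section \ref{sec:isolate} on, $n$ is assumed large. Set
\[
W=\lceil n^{1/20}\rceil,\qquad w=W^3,\qquad\delta=W^{-4}.
\]
If $|z|\geq e^{\delta}$, then $|z|^{W^5}\geq e^W$ exceeds any fixed power of $n$. In particular
\begin{equation}\label{eq:absorb}
n^{O(W)}|z|^{O(W^8)}=|z|^{o(n)}\qquad\text{for }|z|\geq e^\delta .
\end{equation}
We use four sets of exponents, with $i$ ranging over $1,\ldots,W$:
\[
K_1=\{\lceil0.8n\rceil+i\},\quad K_2=\{\lceil0.6n\rceil+iW^5\},\quad K_3=\{i\},\quad K_4=\{iW^2\}.
\]

\section{Roots away from the unit circle}\label{sec:far}

Let $P=\sum a_kx^k\in\Z[x]$ have degree $n\ge3$. Define $\Lambda_\infty(P)$ to be the sum of $\log^+|\alpha|$ over the $\lfloor\log n\rfloor$ roots of largest modulus. Define $\Lambda_0(P)$ to be the maximum of $-\log|a_n|_p$ over the primes $p$ with $p\mid a_n$ and $p\nmid a_{n-1}$, or $0$ if there is no such prime. Put
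\[
\Lambda(P)=\Lambda_\infty(P)+\Lambda_0(P).
\]
This section shows that $\Lambda$ can be made to exceed any given constant. We begin with the random case, in a model more general than that of Theorem \ref{th:random}.

\begin{definition}
The polynomial $f_n$ is \emph{$(B,\eta)$-admissible} if its coefficients are independent random integers, $\eps_0\neq0$, $1\leq|\eps_n|\leq B$, and for each $0<k<n$ there are integers $u_k\neq v_k$ with $|u_k-v_k|\leq B$ that $\eps_k$ takes with probability at least $\eta$ each.
\end{definition}

We sample such a polynomial by declaring each index $0<k<n$ to be \emph{free} independently with probability $2\eta$. A free coefficient is uniform on $\{u_k,v_k\}$, and a non-free one is drawn from the remainder of its law.

We will use the Erd\H{o}s--Littlewood--Offord inequality \cite{erdos} in the following form. If $z_1,\ldots,z_N\in\C$ have modulus at least $1/4$ and $\xi_k$ are independent fair bits, then $\sum\xi_kz_k$ lies in a given disc of radius $A\geq1$ with probability $O(A/\sqrt N)$.

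\begin{lemma}\label{lem:far-random}
For each fixed $\Lambda_*>0$ we have $\P(\Lambda_\infty(f_n)\geq\Lambda_*)\to1$, uniformly over $(B,\eta)$-admissible $f_n$.
\end{lemma}

\begin{proof}
Put $F(z)=z^nf_n(1/z)=\eps_n\prod_\alpha(1-\alpha z)$. Fix $r\in[1/2,1)$, let $z$ be uniform on the circle $|z|=r$ and independent of $f_n$, and let $X=\log^+(1/|F(z)|)$. We claim that $\E X\leq C_0$ for large $n$, where $C_0$ depends on $B,\eta$ but not on $r$.

Choose an integer $\ell$ with $1/(8B)\leq r^\ell\leq1/(4B)$, and let $J\leq J_0:=\lfloor(n-1)/\ell\rfloor$. Condition on everything except the values of the free coefficients among those of $z^\ell,z^{2\ell},\ldots,z^{J\ell}$ in $F$. Two different assignments of these give values of $F(z)$ at distance at least $\frac23(8B)^{-J}$, since the first differing term dominates. Averaging over the free set gives
\[
\P\big(|F(z)|\leq\tfrac14(8B)^{-J}\big)\leq(1-\eta)^J .
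\]
Also $|1-\alpha z|\geq|\sin\arg(\alpha z)|$ for $\alpha\ne0$, so $\E X^2=O(n^2)$. Summing the tail bound up to $J_0$ and using Cauchy--Schwarz beyond it gives $\E X\leq O(1)+O(n(1-\eta)^{J_0/2})$. This proves the claim.

Now fix $\kappa>0$ and $A\geq1$. We have $r^k\geq1/4$ for $k\leq1/(1-r)$, so the Littlewood--Offord inequality lets us fix $r$ with $\P(|F(z)|\leq A)\leq\kappa$ for all large $n$. By Markov's inequality, with probability at least $1-3\kappa$ we have $|F|>A$ on at least half of the circle, and the mean of $\log^+(1/|F|)$ over the circle is at most $C_0/\kappa$. On this event Jensen's formula gives
\[
\sum_\alpha\log^+(r|\alpha|)\geq\tfrac12\log A-C_0/\kappa-\log B ,
\]
which is at least $\Lambda_*$ if $A$ was chosen large. If at most $\lfloor\log n\rfloor$ roots have $|\alpha|>1/r$, this shows $\Lambda_\infty\geq\Lambda_*$. Otherwise $\Lambda_\infty\geq\lfloor\log n\rfloor\log(1/r)$, which exceeds $\Lambda_*$ for large $n$.
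\end{proof}

For an arbitrary polynomial, one coefficient is enough.

\begin{lemma}\label{lem:far-det}
For each $\Lambda_*>0$ there is a positive integer $C_1$ so that the following holds. For every $P\in\Z[x]$ of degree $n\geq3$ there is a $c\in\{0,1,C_1,2C_1\}$ with $\Lambda(P+cx^{n-1})\geq\Lambda_*$.
\end{lemma}

\begin{proof}
If some prime has $-\log|a_n|_p\geq\Lambda_*$, take $c\in\{0,1\}$ with $p\nmid a_{n-1}+c$. Otherwise $|a_n|$ is bounded in terms of $\Lambda_*$. Suppose that $c=0,C_1,2C_1$ all fail, and put $F(z)=z^nP(1/z)$. Then $F$, $F+C_1z$ and $F+2C_1z$ have no zeros in $\mathbb{D}(0,e^{-\Lambda_*})$. On this disc $G=-C_1z/F$ is holomorphic, vanishes at $0$, and omits the values $1$ and $1/2$. By Landau's theorem, $C_1/|a_n|=|G'(0)|$ is at most an absolute constant times $e^{\Lambda_*}$. This is false for large $C_1$.
\end{proof}

\section{Isolating the roots}\label{sec:isolate}

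We need the roots outside the unit circle to be separated so well that a perturbation of low degree barely moves them. We obtain this in two steps.

\begin{definition}
A polynomial $P$ of degree $n$ is \emph{steep} if every $z$ with $|z|\geq e^\delta$ and $|P(z)|\leq|z|^{0.7n}$ is within distance $|z|^{-W^7}$ of a root of $P$. It is \emph{regular} if it is steep and $|P(\zeta)|>|\zeta|^{n/2}$ whenever $P'(\zeta)=0$ and $|\zeta|\geq e^{2\delta}$.
\end{definition}

Both steps use the following consequence of Koebe's theorem. By a critical value of a rational function we mean its value at a zero of its derivative in $\C$.

\begin{lemma}\label{lem:koebe}
Let $F$ be a rational function with $F(\infty)=\infty$, and let $z$ be a point that is not a pole. If $\mathbb{D}(F(z),\tau)$ contains no critical value of $F$, then $|F-F(z)|<\tau$ on $\mathbb{D}(z,\tau/(4|F'(z)|))$.
\end{lemma}

\begin{proof}
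The map $F$ is a covering over $\mathbb{D}(F(z),\tau)$, so it has a univalent inverse branch there which takes values in $\C$ and sends $F(z)$ to $z$. Apply Koebe's one-quarter theorem to this branch.
\end{proof}

\begin{lemma}\label{lem:steep}
In a family of integer polynomials of degree $n$ that differ only in the coefficients indexed by $K_1$, at most $2n$ are not steep.
\end{lemma}

\begin{proof}
Suppose that $2n+1$ members are not steep. Fix one of them, $f$, and write each as $P=f+\sum_{k\in K_1}d_kx^k$. Choose $t_k\in\{1,\ldots,4n^2\}$ so that the $2n+1$ integers $N_P=\sum t_kd_k$ are distinct; a uniformly random choice works with positive probability. Let $\partial=x\frac{d}{dx}$ and define
\[
L_k=\prod_{k'\in K_1\setminus\{k\}}\frac{\partial-k'}{k-k'},\qquad G=\sum_{k\in K_1}t_kx^{-k}L_kf .
\]
For $k,k'\in K_1$, the operator $L_k$ fixes $x^k$ and kills $x^{k'}$ if $k'\neq k$. Hence
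\begin{equation}\label{eq:G}
G+N_P=\sum_{k\in K_1}t_kx^{-k}L_kP .
\end{equation}
The Laurent polynomial $G$ has at most $n+W\le 2n$ critical values. Its top term has degree $n-\min K_1>0$, and its coefficient has modulus at least $1$ because $n-k'\geq W$ for all $k'\in K_1$.

Let $z$ witness that $P$ is not steep. All roots of $P$ are farther than $|z|^{-W^7}$ from $z$, so
\[
|P^{(j)}(z)|\leq(n|z|^{W^7})^j|P(z)|\le(n|z|^{W^7})^j|z|^{0.7n}.
\]
The right side of \eqref{eq:G} and its derivative involve only $j\leq W$ and $k\geq0.8n$. So \eqref{eq:absorb} gives
\[
|G(z)+N_P|\leq|z|^{-n/20},\qquad|G'(z)|\leq|z|^{-n/20}.
\]
If no critical value were within $1/4$ of $G(z)$, then Lemma \ref{lem:koebe} would give $|G-G(z)|<1/4$ on $\mathbb{D}(z,|z|^{n/20}/16)$. This disc contains the unit circle, which contradicts the size of the top coefficient of $G$. Thus each of the $2n+1$ distinct integers $-N_P$ is within $1/3$ of a critical value, which is impossible.
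\end{proof}

A steep polynomial cannot be small on a long connected set outside the circle. Here and below we use that if $|z|\geq e^{2\delta}$ and $|x-z|\leq e^{-W}$, then $\log|x|=(1+o(1))\log|z|$.

\begin{lemma}\label{lem:small}
Let $P$ be steep and $|z|\geq e^{2\delta}$. If $U$ is a connected set containing $z$ on which $|P|\leq|z|^{0.69n}$, then $U\subset\mathbb{D}(z,|z|^{-W^7/2})$.
\end{lemma}

\begin{proof}
Put $\rho=|z|^{-W^7/2}\leq e^{-W^3}$. By steepness, each $x\in U$ with $|x-z|\leq\rho$ is within $\rho^{3/2}$ of a root. So the corresponding distances $|x-z|$ lie in $n$ intervals of length $2\rho^{3/2}$. These cannot cover $[0,\rho]$, and $U$ is connected.
\end{proof}

\begin{lemma}\label{lem:regular}
Consider a family of integer polynomials of degree $n$, any two of which differ only in the coefficients indexed by $K_2$, and by at most $B$ in each. At most $n^2$ members are steep but not regular.
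\end{lemma}

\begin{proof}
We may assume some member $P$ is steep. Put $j=\lceil0.6n\rceil$ and $F=P/x^j$. Each member has the form $x^j(F+E)$, where $E$ is a polynomial in $x^{W^5}$ with $\deg E\leq W^6$ and with coefficients bounded by $B$.

Suppose such a member has a critical point $\zeta$ with $|\zeta|\geq e^{2\delta}$ at which its modulus is at most $|\zeta|^{n/2}$. Then
\[
|(F+E)(\zeta)|\leq|\zeta|^{-n/10}=o(1),\qquad(F+E)'(\zeta)=-\frac j\zeta(F+E)(\zeta)=o(1).
\]
Within distance $|\zeta|^{-W^7}$ of $\zeta$ we have $|E|,|E'|\leq|\zeta|^{2W^6}$. It follows that $|F(\zeta)|,|F'(\zeta)|\leq|\zeta|^{3W^6}$. In particular $|P(\zeta)|\leq|\zeta|^{0.7n}$, so $P$ has a root $\alpha$ within $|\zeta|^{-W^7}$ of $\zeta$, and $E(\alpha)=E(\zeta)+o(1)$.

Some critical value $y$ of $F$ is within $1/10$ of $F(\zeta)$. Indeed, otherwise Lemma \ref{lem:koebe} would give $|P|\leq|\zeta|^{0.69n}$ on $\mathbb{D}(\zeta,|\zeta|^{-4W^6})$, contradicting Lemma \ref{lem:small}. Therefore
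\[
|E(\alpha)+y|\leq1/5 .
\]
There are at most $n$ choices for $\alpha$. There are at most $n$ choices for $y$, since critical points of $F$ are roots of $xP'-jP$. Finally $|\alpha|^{W^5}\geq e^W$, so distinct members have $|E_1(\alpha)-E_2(\alpha)|\geq1/2$, the top term being dominant. Each pair $(\alpha,y)$ thus accounts for at most one member.
\end{proof}

We record what regularity gives. Call $P+D$ a \emph{neighbor} of $P$ if $D\in\Z[x]$, $\deg D\leq w$ and $\|D\|\leq T$.

\begin{lemma}\label{lem:discs}
Let $P$ be regular. For each root $\alpha$ with $|\alpha|\geq e^{3\delta}$, let $U_\alpha$ be the component of $\{|P|<|\alpha|^{0.4n}\}$ containing $\alpha$.
\begin{enumerate}
\item The sets $U_\alpha$ are pairwise disjoint, $\log|x|=(1+o(1))\log|\alpha|$ on $U_\alpha$, and $P$ maps $U_\alpha$ conformally onto $\mathbb{D}(0,|\alpha|^{0.4n})$.
\item Each neighbor of $P$ has exactly one root in each $U_\alpha$, and each of its roots $\beta$ with $|\beta|\geq e^{4\delta}$ lies in some $U_\alpha$.
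\end{enumerate}
\end{lemma}

\begin{proof}
The estimate on $\log|x|$ follows from Lemma \ref{lem:small}. By regularity, $U_\alpha$ then contains no critical point. So $P$ is a proper unramified map from $U_\alpha$ to a disc, and hence is a bijection. If two of the sets met, one would contain the other and so would contain two roots of $P$.

On $U_\alpha$ we have $|D|\leq|\alpha|^{n/20}$, so the first part of (2) is Rouch\'e's theorem. For the second part, note that $|P(\beta)|\leq T|\beta|^w<|\beta|^{0.1n}$. The component of $\{|P|<|\beta|^{0.1n}\}$ containing $\beta$ contains a root $\alpha$. By Lemma \ref{lem:small}, $\log|\alpha|=(1+o(1))\log|\beta|$, so this component lies in $U_\alpha$.
\end{proof}

\section{Few neighbors are reducible}\label{sec:few}

This section is devoted to the following estimate.

\begin{prop}\label{prop:main}
Fix $T\geq1$. Let $P\in\Z[x]$ be regular of degree $n$, with leading coefficient $a$. Suppose that $|a|\leq e^W$ and $\Lambda:=\Lambda(P)\geq100\log(2T)$. Then any set of pairwise coprime reducible neighbors of $P$ has at most $n^{17}$ elements.
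\end{prop}

Throughout the section, denote the neighbors in such a set by $Q_i=P+D_i$. Let $h_i\in\Z[x]$ be a primitive irreducible factor of $Q_i$ of degree at most $n/2$. Its leading coefficient $\ell_i$ divides $a$. It is enough to prove the bound $n^{16}$ when all $h_i$ have the same degree $d$. Set $\theta=d/n\leq1/2$ and $m_i=m(h_i)$.

We start with some crude bounds. All roots of $P$ have modulus at most $e^\Lambda$, so
\[
\|Q_i\|\leq e^W(2e^\Lambda)^n+T\leq e^{4n\Lambda}.
\]
Hence $m_i\leq m(Q_i)\leq4n\Lambda$, and the complex roots of $Q_i$ have modulus at most $e^{4n\Lambda}$. Its roots in $\overline{\Q}_p$ have $|\beta|_p\leq|a|_p^{-1}\leq e^W$.

For $i\neq j$, the resultant $\Res(Q_i,Q_j)=a^{2n}\prod(\beta-\beta')$ is a non-zero integer of modulus $e^{O(n^3\Lambda)}$. Bounding all factors but one shows that, in $\C$ and in every $\overline{\Q}_p$,
\begin{equation}\label{eq:sep}
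\text{roots of $Q_i$ and $Q_j$ are more than $2r$ apart, where }r:=e^{-n^4\Lambda}.
\end{equation}

\subsection{A vector for each factor}

Writing $[\beta]$ for a unit mass at $\beta$, define
\[
\chi_i=\sum_{h_i(\beta)=0}[\beta]-\theta\sum_{Q_i(\beta)=0}[\beta].
\]
This is a signed measure on $\C$, and likewise on each $\overline{\Q}_p$. It has total mass zero and total variation at most $n$.

At the infinite place we use the energy
\[
\la\mu,\nu\ra=-\iint\log|x-y|\,d\mu(x)\,d\nu(y).
\]
It is positive definite on compactly supported signed measures of total mass zero and finite energy \cite[Lemma I.1.8]{ST}. Let $\sigma_i^\infty$ be obtained from $\chi_i$ by replacing each $[\beta]$ with the uniform probability measure on the circle of radius $r$ about $\beta$.

At a prime $p\mid a$ we use the space of real functions of pairs $(t,\mathcal{B})$, where $t\geq r$ and $\mathcal{B}$ is a closed ball of radius $t$ in $\overline{\Q}_p$. The inner product is $\int_r^\infty\sum_{\mathcal{B}}u(t,\mathcal{B})v(t,\mathcal{B})\,dt/t$. Put $\sigma_i^p(t,\mathcal{B})=\chi_i(\mathcal{B})$. The balls of radius $t$ partition $\overline{\Q}_p$ and $\chi_i$ has mass zero, so
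\[
\la\sigma_i^p,\sigma_j^p\ra=-\iint\log\max(|x-y|_p,r)\,d\chi_i(x)\,d\chi_j(y).
\]
Let $\sigma_i$ be the vector with components $\sigma_i^\infty$ and $\sigma_i^p$, $p\mid a$, in the orthogonal sum of these spaces.

\begin{lemma}\label{lem:gram}
We have $\la\sigma_i,\sigma_i\ra\leq n^7\Lambda$. For $i\neq j$,
\begin{align}
\la\sigma_i,\sigma_j\ra&\leq\theta\big(2d\log(2T)+wm_i+wm_j\big),\label{eq:upper}\\
|\la\sigma_i,\sigma_j\ra|&\leq wm_i+wm_j+6wd\Lambda.\label{eq:two}
\end{align}
\end{lemma}

\begin{proof}
There are at most $2W+1$ places. At each of them, the inner product of two smeared unit masses has absolute value at most $n^4\Lambda$. This gives the first bound.

Let $i\neq j$. By \eqref{eq:sep} and the mean value property, the smearing has no effect, and the place $v$ contributes $-\iint\log|x-y|_v\,d\chi_i\,d\chi_j$. For coprime $u,u'\in\Z[x]$ whose leading coefficients divide $a$, let $I(u,u')\geq0$ be the logarithm of the largest divisor of $\Res(u,u')$ coprime to $a$. The product $\prod(x-y)$ over the roots of $u$ and $u'$ is a rational number, and it differs from the resultant only at primes dividing $a$. So the product formula gives
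\[
\la\sigma_i,\sigma_j\ra=-I(h_i,h_j)+\theta I(h_i,Q_j)+\theta I(h_j,Q_i)-\theta^2I(Q_i,Q_j).
\]

At a root $\beta$ of $Q_i$ we have $Q_j(\beta)=(D_j-D_i)(\beta)$. Thus $\Res(h_i,Q_j)$ is $\ell_i^{n-w}$ times the non-zero integer $\ell_i^w\prod_{h_i(\beta)=0}(D_j-D_i)(\beta)$. Since $|(D_j-D_i)(\beta)|\leq2T\max(1,|\beta|)^w$, we obtain
\[
0\leq I(h_i,h_j)\leq I(h_i,Q_j)\leq d\log(2T)+wm_i .
\]
In the same way $I(Q_i,Q_j)\leq n\log(2T)+wm(Q_i)\leq5wn\Lambda$. Both \eqref{eq:upper} and \eqref{eq:two} follow.
\end{proof}

\subsection{A direction for each isolated root}

An \emph{anchor} is a root $\alpha$ of $P$ with $|\alpha|\geq e^{3\delta}$, and its \emph{weight} is $\lambda_\alpha=\log|\alpha|$. If $\Lambda_0(P)>0$, we also count as an anchor one prime $p$ attaining the maximum in its definition, with weight $\lambda_p=\Lambda_0(P)$.

\begin{lemma}\label{lem:anchors}
There are orthonormal vectors $e_A$, indexed by the anchors, with
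\[
\la\sigma_i,e_A\ra=c_i(A)\sqrt{n\lambda_A/5},\qquad c_i(A)\in\{1-\theta,-\theta\}.
\]
For a root $\alpha$ we have $c_i(\alpha)=1-\theta$ exactly when $h_i$ has a root in $U_\alpha$.
\end{lemma}

\begin{proof}
Let $\alpha$ be a root anchor and $L=n\lambda_\alpha/5$. Define $\varphi$ to be $0$ outside $U_\alpha$, and on $U_\alpha$ put
\[
\varphi=\min\big(L,\ \log^+(|\alpha|^{0.3n}/|P|)\big).
\]
Transport the uniform probability measures on the circles of radii $|\alpha|^{0.1n}$ and $|\alpha|^{0.3n}$ to $U_\alpha$ by $P^{-1}$, and let $\nu_\alpha$ be the first minus the second. Then $\varphi$ is continuous and compactly supported, with $\Delta\varphi=-2\pi\nu_\alpha$. So it is the logarithmic potential of $\nu_\alpha$, and $\la\mu,\nu_\alpha\ra=\int\varphi\,d\mu$. In particular $\la\nu_\alpha,\nu_\alpha\ra=L$, and the different $\nu_\alpha$ are orthogonal because the $U_\alpha$ are disjoint.

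Suppose that the closed disc of radius $r$ about a root $\beta$ of $Q_i$ meets $U_\alpha$. On this disc $|P'|\leq e^{O(n^2\Lambda)}\le 1/r$, so
\[
|P|\leq T|\beta|^w+1\leq|\alpha|^{0.1n}.
\]
The disc therefore lies in $U_\alpha$, and $\varphi=L$ on it. It follows that $\la\sigma_i,\nu_\alpha\ra=L\chi_i(U_\alpha)$. By Lemma \ref{lem:discs}, we may take $e_\alpha=\nu_\alpha/\sqrt L$.

For the prime anchor put $q=|a|_p^{-1}$. The coefficient of $x^{n-1}$ in $Q_i$ is a $p$-adic unit. So the Newton polygon shows that $Q_i$ has one root $\beta_i$ with $|\beta_i|_p=q$, and that its other roots have absolute value at most $1$. Hence
\[
q^{n-2}|\beta_i-\beta_j|_p=|Q_j(\beta_i)|_p=|(D_j-D_i)(\beta_i)|_p\leq q^w .
\]
For each $t\in[q^{-n/5},1]$, a single ball of radius $t$ thus contains all the $\beta_i$ and no other roots. Note that $q^{-n/5}\ge r$. Let $e_p$ be the normalized indicator of the set of these pairs $(t,\mathcal{B})$.
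\end{proof}

\subsection{Counting the vectors}

We use two elementary inequalities. The second is a form of Welch's bound \cite{welch}.

\begin{lemma}\label{lem:hilbert}
Let $\sigma_1,\ldots,\sigma_R$ be vectors with $\la\sigma_i,\sigma_i\ra\leq K$, and let $\gamma>0$.
\begin{enumerate}
\item If a unit vector $e$ has $\la\sigma_i,e\ra\geq\sqrt\gamma$ for all $i$, and $\la\sigma_i,\sigma_j\ra\leq\gamma/2$ for $i\neq j$, then $R\leq2K/\gamma$.
\item If the projections of the $\sigma_i$ to a subspace of dimension at most $n$ all have squared length at least $\gamma$, and $|\la\sigma_i,\sigma_j\ra|\leq\gamma/\sqrt{2n}$ for $i\neq j$, then $R\leq2nK^2/\gamma^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), the squared length of $\sum\sigma_i$ is at least $R^2\gamma$ and at most $RK+R^2\gamma/2$.

For (2), let $\Gamma$ and $\Gamma'$ be the Gram matrices of the vectors and of their projections. Both $\Gamma'$ and $\Gamma-\Gamma'$ are positive semidefinite, so $\operatorname{tr}(\Gamma'^2)\leq\operatorname{tr}(\Gamma^2)$. Since $\Gamma'$ has rank at most $n$,
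\[
R^2\gamma^2\leq(\operatorname{tr}\Gamma')^2\leq n\operatorname{tr}(\Gamma^2)\leq nRK^2+R^2\gamma^2/2 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:main}]
We split the indices into three cases according to the size and the source of $m_i$. In each case we take $K=n^7\Lambda$.

\medskip
\noindent\emph{Case 1: $m_i\leq d\Lambda/(100w)$.}
Let $\mathcal{A}$ consist of the anchors among the $\lfloor\log n\rfloor$ largest roots of $P$, together with the prime anchor if there is one. Their total weight is at least $\Lambda-3\delta\log n=\Lambda-o(1)$. Sort the indices into at most $2n$ classes according to $(c_i(A))_{A\in\mathcal{A}}$.

Within a class, all $\sigma_i$ have the same projection to the span of $\{e_A:A\in\mathcal{A}\}$. Since $|c_i(A)|\geq\theta$, its squared length is at least $\gamma:=\theta^2n\Lambda/6$. On the other hand, \eqref{eq:upper} gives
\[
\la\sigma_i,\sigma_j\ra\leq\theta d\Lambda/25\leq\gamma/2 .
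\]
By Lemma \ref{lem:hilbert}(1), each class has at most $12n^8$ members.

\medskip
\noindent\emph{Case 2: $m_i>d\Lambda/(100w)$ and $\log|\ell_i|\leq m_i/2$.}
Since $m_i\leq4n\Lambda$, we may sort the indices into $O(\log n)$ classes, each of the form $\mathfrak m\leq m_i\leq2\mathfrak m$ with $\mathfrak m\geq d\Lambda/(100w)$.

The sum of $\log^+|\beta|$ over the roots of $h_i$ is at least $m_i/2$. The roots with $|\beta|<e^{4\delta}$ contribute at most $4\delta d=o(m_i)$. By Lemma \ref{lem:discs}, the root anchors with $c_i(\alpha)=1-\theta\geq1/2$ therefore have total weight at least $m_i/3$. So the projection of $\sigma_i$ to the span of the at most $n$ vectors $e_\alpha$ has squared length at least $\gamma:=n\mathfrak m/60$, and $\gamma\geq\Lambda$. By \eqref{eq:two}, and because $w^2=O(n^{0.3})$,
\[
|\la\sigma_i,\sigma_j\ra|=O(w^2\mathfrak m)\leq\gamma/\sqrt{2n}.
\]
By Lemma \ref{lem:hilbert}(2), each class has at most $2n^{15}$ members.

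\medskip
\noindent\emph{Case 3: $m_i>d\Lambda/(100w)$ and $\log|\ell_i|>m_i/2$.}
This case does not arise for monic $P$. Here $|\ell_i|>1$ and $m_i<2W$, so $d\Lambda<200W^4$. Sort the indices into at most $2W$ classes according to a prime $p\mid\ell_i$.

Let $u(t,\mathcal{B})=-1$ if $1\leq t\leq e^W$ and $0\in\mathcal{B}$, and let $u=0$ otherwise. Then $\la u,u\ra=W$. By Gauss's lemma, the sum of $\log^+|\beta|_p$ equals $-\log|\ell_i|_p$ over the roots of $h_i$, and is at most $-\log|a|_p$ over those of $Q_i$. Hence
\[
\la\sigma_i,u\ra=\int\log^+|x|_p\,d\chi_i(x)\geq\log2-\theta W\geq\tfrac12 .
\]
By \eqref{eq:upper} we have $\la\sigma_i,\sigma_j\ra=O(W^8/n)=o(1/W)$. So Lemma \ref{lem:hilbert}(1) applies with $\gamma=1/(4W)$, and each class has at most $8Wn^7\Lambda\leq n^8$ members.

\medskip
In total there are $O(n^{15}\log n)$ indices, which is at most $n^{16}$ for large $n$.
\end{proof}

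\section{Sparse random perturbations}\label{sec:proofs}

It remains to deal with neighbors that share a root. Let $\mathcal{U}$ consist of $0$ and the roots of unity of degree at most $W$. Those roots of unity have order $O(W^{3/2})$. Set $s=800$, so that
\begin{equation}\label{eq:binom}
\binom Ns\geq n^{19}\qquad\text{for }N\geq\sqrt W\text{ and }n\text{ large}.
\end{equation}

\begin{lemma}\label{lem:sparse}
Let $P$ and $T$ be as in Proposition \ref{prop:main}, and let $D_0\in\Z[x]$ have $\deg D_0\leq w$ and $\|D_0\|+2sB\leq T$. Let $K_3'\subset K_3$ and $K_4'\subset K_4$ each have at least $\sqrt W$ elements, and let $b_k$ be integers with $1\leq|b_k|\leq B$. Choose $s$-element subsets $S_3\subset K_3'$ and $S_4\subset K_4'$ uniformly and independently, and put
\[
Q=P+D_0+\sum_{k\in S_3\cup S_4}b_kx^k .
\]
Then $\P(Q\text{ is reducible and has no root in }\mathcal{U})\leq1/n$.
\end{lemma}

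\begin{proof}
Among the reducible outcomes of $Q$, take a maximal pairwise coprime set. By Proposition \ref{prop:main} its members have at most $n^{18}$ roots in all, and every reducible outcome vanishes at one of them. So it suffices to show that $\P(Q(\beta)=0)\leq n^{-19}$ for each algebraic number $\beta\notin\mathcal{U}$.

If $\deg\beta>W$, condition on $S_4$. Two choices of $S_3$ give polynomials whose difference is non-zero and of degree at most $W$. At most one of them vanishes at $\beta$, and \eqref{eq:binom} applies.

If $\deg\beta\leq W$, condition on $S_3$. Suppose two choices of $S_4$ both give $Q(\beta)=0$. Then $\beta^{W^2}$ is a root of a non-zero $E\in\Z[x]$ with $\|E\|\leq T$, so the Weil height of $\beta$ is at most $W^{-2}\log T$. But $\beta$ is neither zero nor a root of unity. Dobrowolski's theorem \cite{dobrowolski} implies that such a number of degree at most $W$ has height at least $c/(W\log^3W)$, with $c>0$ absolute. This is a contradiction for large $n$, and \eqref{eq:binom} applies again.
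\end{proof}

We now prove a uniform version of Theorem \ref{th:random}. It covers, for example, an arbitrary monic polynomial with non-zero constant term whose middle coefficients are perturbed by independent fair bits.

\begin{theorem}\label{th:admissible}
For fixed $B$ and $\eta$ we have $\P(f_n\text{ is irreducible})\to1$, uniformly over $(B,\eta)$-admissible $f_n$.
\end{theorem}

\begin{proof}
With probability $1-o(1)$ there are at least $\eta n$ free indices, and each of $K_1,\ldots,K_4$ contains at least $\sqrt W$ of them. Given such a free set and all non-free coefficients, $f_n$ is uniform on a discrete cube.

Conditioning further on the coefficients outside $K_1$ or outside $K_2$, Lemmas \ref{lem:steep} and \ref{lem:regular} show that $f_n$ fails to be regular with probability at most $(2n+n^2)2^{-\sqrt W}$. By the Littlewood--Offord inequality, applied to one root of unity of each order, $f_n$ has a root in $\mathcal{U}$ with probability $O(W^{3/2}n^{-1/2})=o(1)$. Put $T=2sB$. By Lemma \ref{lem:far-random}, $\Lambda(f_n)\geq100\log(2T)$ with probability $1-o(1)$.

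Now choose uniform $s$-element sets $S_3$ and $S_4$ of free indices in $K_3$ and $K_4$. Let $\tilde f_n$ be obtained from $f_n$ by exchanging the values $u_k$ and $v_k$ at each $k\in S_3\cup S_4$. This operation preserves the uniform measure on the cube, so $\tilde f_n$ and $f_n$ have the same law. Given $f_n$, the polynomial $\tilde f_n$ is of the form in Lemma \ref{lem:sparse} with $P=f_n$ and $D_0=0$. Hence
\[
\P(\tilde f_n\text{ is reducible})\leq o(1)+\frac1n+\P(\tilde f_n\text{ has a root in }\mathcal{U})=o(1).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:random}]
Let $u\neq v$ be two atoms of the law, and let $\eta$ be the smaller of their masses. For $B\geq|u-v|$, conditioning on $\eps_0\neq0$ and $1\leq|\eps_n|\leq B$ makes $f_n$ a $(B,\eta)$-admissible polynomial. Apply Theorem \ref{th:admissible} and then let $B\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:turan}]
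For bounded $n$, Eisenstein's criterion at $2$ suffices and keeps monic polynomials monic. So let $n$ be large. We may assume $|a_n|\leq e^W$. Otherwise we replace $a_0$ by $1$ if it is zero and reverse the order of the coefficients, which preserves irreducibility.

Set $B=1$ and $T=2s+1003$, and take $C_1$ from Lemma \ref{lem:far-det} with $\Lambda_*=100\log(2T)$. Choose uniform independent $s$-element subsets $S_1\subset K_1$ and $S_2\subset K_2$. By Lemmas \ref{lem:steep} and \ref{lem:regular} and \eqref{eq:binom}, with positive probability all four polynomials
\[
f+\sum_{k\in S_1\cup S_2}x^k+cx^{n-1},\qquad c\in\{0,1,C_1,2C_1\},
\]
are regular. Fix such $S_1$ and $S_2$. By Lemma \ref{lem:far-det}, one of the four, say $P$, has $\Lambda(P)\geq\Lambda_*$.

Let $D_0=c_0+x^{k_1}+x^{k_2}+x^{k_3}$, where $c_0$ is uniform on $\{1,\ldots,1000\}$ and $k_1,k_2,k_3$ are uniform on $K_3$, all independent. Form $Q$ as in Lemma \ref{lem:sparse}, with all $b_k=1$, $K_3'=K_3$ and $K_4'=K_4$. We bound the probability that $Q$ has a root in $\mathcal{U}$. Clearly $\P(Q(0)=0)\leq1/1000$.

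Let $\zeta\in\mathcal{U}$ have order $q$. Every atom of $\zeta^{k_1}$ has mass at most $\pi_q:=2/\min(q,W)$. A non-zero complex number is the sum of at most two ordered pairs of unit vectors. Separating the case $\zeta^{k_3}=y$, we get
\[
\P(\zeta^{k_1}+\zeta^{k_2}+\zeta^{k_3}=y)\leq3\pi_q^2\qquad\text{for all }y\in\C,
\]
and this probability vanishes if $|y|>3$. Given $S_3$ and $S_4$, at most $7$ values of $c_0$ can therefore lead to $Q(\zeta)=0$. So $\P(Q(\zeta)=0)\leq21\pi_q^2/1000$. Summing over the orders $q=O(W^{3/2})$ gives
\[
\P(Q\text{ has a root in }\mathcal{U})\leq\frac1{1000}+\frac{84}{1000}\Big(\sum_{q\geq1}q^{-2}+o(1)\Big)<\frac12 .
\]
Together with Lemma \ref{lem:sparse}, this shows that some outcome $g$ of $Q$ is irreducible. It has the same degree and leading coefficient as $f$, and $\|f-g\|\leq2s+2C_1+T$.
\end{proof}

\end{document}
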